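\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\RR}{{\mathbb{R}}}

\title[Mirzakhani's conjecture and cylinder degenerations]{A reduction of Mirzakhani's conjecture on orbit closures to rank at most six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

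\begin{abstract}
Mirzakhani's conjecture, in its present form, predicts that every $\GL(2,\RR)$-orbit closure of rank at least three is a locus of covers of a stratum. We show that every counterexample of rank at least seven degenerates to a smaller counterexample, in any genus and any stratum. Hence the conjecture holds in all ranks as soon as it holds in ranks three to six.
\end{abstract}

\maketitle

\section{Introduction}

Let $\calQ(\mu)$ be a stratum of quadratic differentials with at most simple poles. We allow squares of Abelian differentials and refer to the points of $\calQ(\mu)$ as {\em flat surfaces}. A $\GL^+(2,\RR)$-orbit closure $N\subseteq\calQ(\mu)$ is an algebraic variety which is linear in period coordinates \cite{emm,filip}. Its {\em rank} is half the dimension of the image of its tangent space in absolute cohomology.

A {\em cover} of flat surfaces is a holomorphic map which pulls back one differential to the other. If $\rank(N)\geq2$, a surface $Y$ with dense orbit in $N$ has a smallest quotient $Y\to Y_{\min}$, see \cite{moeller,aw-marked}.

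\begin{definition}
An orbit closure $N$ of rank at least two is {\em trivial} if the orbit closure of $Y_{\min}$ is a connected component of a stratum.
\end{definition}

In other words, a trivial orbit closure is a locus of covers of a whole component of a stratum. Mirzakhani conjectured that all orbit closures of rank at least two are trivial. This is false in rank two \cite{mmw,emmw,apisa-jia,lam}. No counterexample of larger rank is known, and Apisa and Wright \cite{aw-high} single out the question whether
\begin{center}
{\em every orbit closure of rank at least three is trivial.}
\end{center}
We call this statement Mirzakhani's conjecture.

A totally geodesic subvariety of $\calM_{g,n}$ of dimension $r$ gives an orbit closure of rank $r$ \cite{wright-tg}. For these orbit closures Benirschke \cite{benirschke} bounded the rank in terms of the number of simple zeros, and the conjecture has since been proved by Jia \cite{jia}; see also \cite{apisa-jia}. A totally geodesic orbit closure contains a linear system of differentials on a fixed curve, which is not available in general. The other known cases restrict either the stratum or the genus. They include hyperelliptic components \cite{apisa-hyp}, principal strata \cite{apisa-jia}, and orbit closures of Abelian differentials of genus $g$ and rank at least $\tfrac g2+1$ \cite{mw-full,aw-high}.

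Our main result is an inductive step for the conjecture, with no hypothesis on the genus, the zeros or the field of definition.

\begin{thm}\label{thm:main}
Let $N$ be a nontrivial orbit closure of rank $r\geq 7$ in genus $g$. Then there exists a nontrivial orbit closure $N'$ in genus at most $g$ with
\[
\dim N'<\dim N,\qquad \rank(N')\in\{r-1,r\}.
\]
One can take for $N'$ the orbit closure of a component of a cylinder degeneration of $Y_{\min}$, for a suitable $Y\in N$.
\end{thm}

Repeating the degeneration produces a nontrivial orbit closure of every rank between $6$ and $r$. Thus a single rank controls all larger ones.

\begin{cor}\label{cor:main}
Let $R\geq 6$. If all orbit closures of rank $R$ in genus at most $g$ are trivial, then so are all orbit closures of rank at least $R$ in genus at most $g$. In particular, Mirzakhani's conjecture is true if and only if it is true in ranks $3$, $4$, $5$ and $6$.
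\end{cor}

We do not prove the conjecture in these four ranks, and so it remains open.

The idea of recovering a cover from several cylinder degenerations is due to Apisa and Wright \cite{aw-diamonds}. Their Diamond Lemma glues two covers which respect the cylinders and agree on a common degeneration. Three things can go wrong in general. A degeneration can create new cylinders, so that the covers no longer respect the old ones. It can be disconnected, with components covering different surfaces. Finally, it can acquire extra symmetries, so that the covers disagree. In \cite{aw-high} the high rank hypothesis rules out disconnected degenerations and covers of large degree.

We allow all of these phenomena and use four degenerations at once. A computation with the symplectic form shows that the creation of new cylinders is recorded by a bipartite graph, so among seven classes of cylinders there are four which do not interfere (Proposition~\ref{prop:four}). The extra symmetries have order at most two (Proposition~\ref{prop:level}). One of the four classes is used to remove this ambiguity, and the other three to glue.

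\section{Cylinder degenerations}

A flat surface $Y$ comes with a finite set $\Sigma$ of marked points containing the zeros and poles. Let $\widehat Y$ be its holonomy double cover, which consists of two copies of $Y$ if the differential is a square. We write
\[
p:H^1_-(Y,\Sigma)\to H^1_-(Y)
\]
for the anti-invariant part of $H^1(\widehat Y,\widehat\Sigma;\CC)\to H^1(\widehat Y;\CC)$, and set $h(Y)=\dim H^1_-(Y)$. Results on Abelian differentials are applied to $\widehat Y$. The tangent space $T\subseteq H^1_-(Y,\Sigma)$ of an orbit closure is defined over $\RR$, and there are only countably many orbit closures \cite{emm}. The space $p(T)$ is symplectic \cite{aem}.

After choosing a lift to $\widehat Y$, we regard a saddle connection or a closed curve $\gamma$ with trivial holonomy as a functional on $T$, with period $\gamma(Y)$. A functional is {\em absolute} if it factors through $p$. We denote by $\langle\,,\rangle$ the dual symplectic form on absolute functionals. Parallel cylinders whose core curves are proportional on $T$ are {\em equivalent}. The {\em standard twist} of an equivalence class is the sum $\sigma$ of the Poincar\'e duals of its core curves, weighted by the heights.

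We use the following known results.

\begin{enumerate}
\item[(A)] {\em Minimal quotients} \cite{moeller,aw-marked}. Suppose $Y$ is connected and its orbit closure has rank at least two. There is a cover $Y\to Y_{\min}$ which factors through every cover $Y\to Y'$. In particular $Y'_{\min}=Y_{\min}$, and $Y_{\min}$ has no nontrivial automorphisms. We say $Y$ is {\em minimal} if $Y=Y_{\min}$.

\item[(B)] {\em Marked points} \cite{apisa-marked,aw-marked}. Suppose $Z$ is minimal and its orbit closure is a component of a stratum of rank at least two. If finitely many regular points of $Z$ are marked, the orbit closure is a component of the stratum with marked points. (By these references such a component has no periodic points, and there are no relations between marked points with distinct images in $Z_{\min}$.)

\item[(C)] {\em Cylinders} \cite{wright-cyl}. The standard twist of an equivalence class lies in $T$. An orbit closure of rank $r$ contains a horizontally periodic surface whose core curves span a subspace of $T^*$ of dimension $r$.

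\item[(D)] {\em The boundary} \cite{mw-boundary,chen-wright}, \cite[Section 3]{aw-high}. Suppose surfaces in $N$ degenerate to a possibly disconnected flat surface $Y'$, with space of vanishing cycles $V$. Then $Y'$ lies on an invariant subvariety $N'$ of a product of strata with tangent space $T'=T\cap\Ann(V)$. The intersection form of $Y'$ is the restriction of that of $Y$, and $p(T')$ is symplectic. Suppose moreover that $N'$ is not a product. Then for every component $W$ of $Y'$, the image of $T'$ in $H^1_-(W,\Sigma)$ is the tangent space to an orbit closure containing $W$, and $p(T')\to H^1_-(W)$ is injective.
\end{enumerate}

Let $w$ be a core curve of an equivalence class with standard twist $\sigma$. Suppose $v\in T$ is any linear combination of the duals of its core curves. Then the intersection pairing with $v$ is a multiple of $w$ as a functional on $T$, and the multiple is nonzero for $v=\sigma$. Since $p(T)$ is symplectic, $p(v)$ is a multiple of $p(\sigma)$, and there is $c\neq 0$ such that
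\begin{equation}\label{eq:dual}
\ell(\sigma)=c\,\langle w,\ell\rangle\quad\text{for all absolute functionals }\ell .
\end{equation}
Note also that on $\widehat Y$ a closed geodesic $\gamma$ in another direction crosses all cylinders of the class with the same sign. Hence $\gamma(\sigma)=0$ if and only if $\gamma$ is disjoint from them.

\subsection*{Collapsing disjoint classes}
For the rest of this section $N$ is an orbit closure of rank $r\geq2$. We say $Y\in N$ is {\em generic} if its orbit is dense and parallel saddle connections of $Y$ are proportional on $T$. Almost every surface is generic. On a generic surface an equivalence class consists of all cylinders in one direction.

On the periodic surface from (C), choose core curves $w_1,\ldots,w_r$ which are independent on $T$. By \eqref{eq:dual} we have $\langle w_i,w_j\rangle=0$. On a nearby generic surface $Y$ they determine equivalence classes $\calC_1,\ldots,\calC_r$ in distinct directions $\theta_1,\ldots,\theta_r$. Using \eqref{eq:dual} again, these classes are pairwise disjoint. We fix the following notation.
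\begin{itemize}
\item $\sigma_i$ is the standard twist of $\calC_i$, and $A_i\subseteq T$ is the space of all combinations of the duals of core curves of $\calC_i$ which lie in $T$.
\item The {\em region} $R_i$ is the closure of the union of the cylinders of $\calC_i$. Distinct regions meet only in $\Sigma$.
\item $\tau_i$ is a saddle connection crossing one cylinder of $\calC_i$ from one boundary to the other. We choose it not to be absolute whenever this is possible. Then $\tau_i(\sigma_j)\neq0$ if and only if $i=j$.
\item $\Gamma_i$ is the union of all saddle connections in $R_i$ parallel to $\tau_i$.
\end{itemize}
If $\tau_i$ is absolute, then $A_i=\CC\sigma_i$. Indeed, an element of $A_i\cap\ker p$ then vanishes on the cross curves of all cylinders of $\calC_i$, and so it is zero.

The cylinders of $\calC_i$ and the edges of $\Gamma_i$ persist under small deformations. We choose $Y$ so that their number is locally maximal. Then the configuration is the same on all generic surfaces in a neighborhood, and ``almost every $Y$'' refers to this neighborhood.

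\begin{lemma}\label{lem:exit}
Straight segments in $R_i\setminus\Sigma$ parallel to $\tau_i$ have bounded length.
\end{lemma}

\begin{proof}
Rotate so that $\tau_i$ is horizontal. If the statement fails, $R_i$ contains a periodic or minimal component $S$ of the horizontal foliation.

We first find a cylinder in $S$ which is transverse to $\calC_i$. By \cite{minsky-weiss,smillie-weiss} there are times $t_n\to\infty$ such that the horocycle translates $u_{t_n}Y$ converge to a horizontally periodic surface. Its cylinders persist on $u_{t_n}Y$ and fill almost all of the area. For large $n$ they are not crossed by $\partial S$, which consists of horizontal saddle connections of fixed length. Thus one of them, say $D$, lies in $S$. It does not belong to $\calC_i$, since the circumferences of $\calC_i$ on $u_{t_n}Y$ tend to infinity.

Let $\calD$ be the equivalence class of $D$ on $Y$, with standard twist $\sigma_\calD$. The proportion of a core curve $\gamma$ of $\calD$ lying in $R_i$ is $|\gamma(\sigma_i)|$ divided by the component of $\gamma(Y)$ perpendicular to $\theta_i$. This ratio is the same for all cylinders of $\calD$, so all of them lie in $R_i$. Hence $\sigma_\calD$ vanishes on the saddle connections in $\partial R_i\neq\emptyset$, and by genericity $w_i(\sigma_\calD)=0$. This is impossible, because $D$ crosses a cylinder of $\calC_i$.
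\end{proof}

For $I\subseteq\{1,\ldots,r\}$ we define a flat surface $Y_I$ by {\em collapsing} the regions $R_i$, $i\in I$. We delete the interior of $R_i$, glue its boundary along the segments parallel to $\tau_i$, and mark the images of $\Sigma$. The image of $R_i$ is a union of saddle connections, the {\em $i$-th seam}. The surface $Y_I$ can be disconnected, and the complement of its marked points is homeomorphic to the complement of $\Sigma\cup\bigcup_{i\in I}\Gamma_i$ in $Y$. In period coordinates,
\begin{equation}\label{eq:collapse}
Y_I=Y-\sum_{i\in I}\frac{\tau_i(Y)}{\tau_i(\sigma_i)}\,\sigma_i .
\end{equation}
The segment from $Y$ to this point is a path of cylinder deformations in $N$. It converges to $Y_I$, and the edges of the $\Gamma_i$ span the vanishing cycles. This is a cylinder degeneration in the sense of \cite{mw-boundary,aw-high}. By (D), the surface $Y_I$ lies on an invariant subvariety $N_I$ with tangent space
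\[
T_I=\{v\in T:\ \tau_i(v)=0\text{ for all }i\in I\}.
\]
Let $r_I$ be half the rank of the intersection form on $T_I$. Adding one element to $I$ lowers $r_I$ by at most one.

\begin{prop}\label{prop:generic}
For almost every $Y$, every $I$ and every component $W$ of $Y_I$, the tangent space to the orbit closure of $W$ is the image of $T_I$. This orbit closure has rank $r_I$.
\end{prop}

\begin{proof}
Suppose $N_I$ is a product, corresponding to $Y_I=Y'\sqcup Y''$. Since $Y$ is connected, some region $R_i$ with $i\in I$ borders on both $Y'$ and $Y''$. The saddle connections in $\partial R_i$ are proportional on $T_I$ and have nonzero period on $Y_I$. So $Y'$ cannot be rescaled while $Y''$ is fixed, a contradiction.

Thus all of (D) applies. By countability, it suffices to show that the real analytic map $Y\mapsto Y_I$ in \eqref{eq:collapse} does not take values in a proper complex subspace of $T_I$. Its derivative is the identity modulo $A=\bigoplus_{i\in I}A_i$. It is also the identity on $e^{\sqrt{-1}\,\theta_i}v$ for real $v\in A_i\cap\ker\tau_i$, since this shear changes neither the heights nor the periods of the $\tau_j$. These vectors span $A\cap T_I$ over $\CC$. Hence the image of the derivative spans $T_I$.
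\end{proof}

We write $Y_j$, $T_j$, $r_j$ if $I=\{j\}$. For $i\neq j$, we say that $j$ {\em disturbs} $i$ if $Y_j$ has a cylinder in direction $\theta_i$ which does not belong to $\calC_i$.

\begin{prop}\label{prop:four}
For almost every $Y$, the graph on $\{1,\ldots,r\}$ which joins two indices if one disturbs the other is bipartite. In particular, if $r\geq7$, there are four indices none of which disturbs another.
\end{prop}

\begin{proof}
Suppose $j$ disturbs $i$, and let $\gamma$ be the core curve of a new cylinder. It crosses the $j$-th seam, since otherwise it would be a closed geodesic on $Y$. Inserting the collapsed segments turns $\gamma$ into a closed curve on $Y$. All crossings have the same sign, so $\gamma(\sigma_j)\neq0$.

First, we claim that $\tau_j$ is absolute. Otherwise choose a real vector $v\in T\cap\ker p$ with $\tau_j(v)\neq0$, and move $Y$ in the direction $e^{\sqrt{-1}\,\theta_j}v$. This changes neither $\sigma_j$ nor the absolute periods of $Y$. By \eqref{eq:collapse}, the period of $\gamma$ on $Y_j$ moves with nonzero speed in direction $\theta_j$, while $\theta_i$ is fixed. So $\gamma$ is parallel to $\calC_i$ only on a set of measure zero, and there are countably many choices for $\gamma$.

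Hence $A_j=\CC\sigma_j$, and $Y\mapsto Y_j$ is a linear projection onto $T_j$. For almost every $Y$, the parallel curves $\gamma$ and $w_i$ are therefore proportional on $T_j$. On $T$ we obtain
\[
\gamma=a\,w_i+b\,\tau_j,\qquad a,b\neq0.
\]
The curve $\gamma$ is the core curve of a cylinder on surfaces close to the end of the path from $Y$ to $Y_j$. Let $\calD$ be its equivalence class on such a surface, and let $l\neq j$. No cylinder of $\calD$ crosses $\calC_l$, because $\gamma(\sigma_l)=0$. None belongs to $\calC_l$, because $\gamma(\sigma_j)\neq0$. Thus $\calD$ is disjoint from $\tau_l$. If $\tau_l$ is absolute, \eqref{eq:dual} gives
\[
a\,\langle w_i,\tau_l\rangle+b\,\langle\tau_j,\tau_l\rangle=0.
\]
The first term is nonzero exactly for $l=i$. We conclude that, for absolute $\tau_l$,
\begin{equation}\label{eq:neighbor}
\langle\tau_j,\tau_l\rangle\neq0\iff l=i.
\end{equation}

Divide the indices into three sets. Let $P$ consist of those $i$ for which $\tau_i$ is not absolute, let $P'$ consist of the indices which disturb an element of $P$, and let $P''$ be the rest. Elements of $P$ disturb nothing. If $j\in P'$, then $\tau_j$ is orthogonal to all absolute $\tau_l$ by \eqref{eq:neighbor}, so $j$ is joined only to elements of $P$. All remaining edges lie in $P''$. If $j\in P''$ disturbs $i$, then \eqref{eq:neighbor} shows that $i$ is the only neighbor of $j$. Hence the graph on $P''$ is a forest, and the whole graph is bipartite.
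\end{proof}

\section{Gluing the covers}

Replacing $N$ by the orbit closure of $Y_{\min}$ preserves the rank and triviality, and increases neither the genus nor the dimension. We can therefore assume that generic surfaces in $N$ are minimal. Throughout this section $r\geq7$, the surface $Y$ satisfies Propositions~\ref{prop:generic} and \ref{prop:four}, and $J$ is a set of four indices none of which disturbs another. We assume:
\begin{equation}\label{eq:hyp}
\text{for $j\in J$, every component of $Y_j$ has trivial orbit closure.}
\end{equation}
Our goal is to show that $N$ is a component of a stratum.

It is convenient to record the regions which are kept. For $I\subseteq J$ set
\[
Y^I:=Y_{J\setminus I},
\]
and abbreviate $Y^{\{i\}}$ and $Y^{\{i,l\}}$ to $Y^i$ and $Y^{il}$. If $V$ is a component of $Y^{I'}$ and $I\subseteq I'$, then collapsing $V$ gives a union $V^I$ of components of $Y^I$. We say these components {\em come from} $V$. Following a path in the connected surface $Y\setminus\Sigma$ shows:
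\begin{itemize}
\item[($*$)] Any two components of $Y^I$ are linked by a chain in which consecutive terms come from the same component of $Y^{I\cup\{l\}}$, for some $l\in J\setminus I$ depending on the step.
\end{itemize}

Let $W$ be a component of $Y_j$, $j\in J$, and let
\[
\pi_W:W\to Z_W
\]
be its minimal quotient. For $i\in J\setminus\{j\}$, the set $R_i\cap W$ is the closure of the union of all closed geodesics of $W$ in direction $\theta_i$, because $j$ does not disturb $i$. Hence it is the full preimage of a region of $Z_W$. Collapsing this region along the direction of $\tau_i$ commutes with $\pi_W$. We obtain covers
\[
\pi_W^I:W^I\to Z_W^I,\qquad I\subseteq J\setminus\{j\},
\]
of the same degree as $\pi_W$, which agree with $\pi_W$ away from the collapsed regions. The surface $Z_W^\emptyset$ need not be minimal. To bound the failure we use Riemann--Hurwitz.

\begin{lemma}\label{lem:rh}
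If $Z'\to Z$ is a cover of connected flat surfaces of degree $d\geq3$, then $h(Z')\geq 2h(Z)-4$.
\end{lemma}

\begin{proof}
Suppose $Z$ has genus $g$ and $n$ singularities of odd order. Then
\[
h(Z)=2g-2+n+2\delta,
\]
where $\delta=1$ if the differential is a square and $\delta=0$ otherwise. Over a singularity of odd order, the total ramification plus the number of preimages of odd order equals $d$ minus the number of preimages with even ramification index. This is at least $\lceil d/2\rceil\geq2$, and so
\[
h(Z')\geq d(2g-2)+n\lceil d/2\rceil+2\delta .
\]
For $g\geq1$ the right side is at least $2h(Z)-2$. For $g=0$ we have $n\geq4$, and it is at least $(n-4)\lceil d/2\rceil\geq 2h(Z)-4$.
\end{proof}

\begin{prop}\label{prop:level}
All components of $Y^\emptyset$ have the same minimal quotient $Z$. For every $j\in J$ and every component $W$ of $Y_j$, the surface $Z_W^\emptyset$ is connected and $Z_W^\emptyset\to Z$ has degree at most two.
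\end{prop}

\begin{proof}
Put $r_0=r_J\geq r-4\geq3$. The main step is the inequality
\begin{equation}\label{eq:h}
h(Z_W^\emptyset)<4r_0-4.
\end{equation}
Mark on $Z_W$ its singularities and the images of the marked points of $W$. By \eqref{eq:hyp} and (B), its orbit closure is a component of a stratum with marked points. By Proposition~\ref{prop:generic}, there is thus a linear map
\[
u:H^1_-(Z_W,\Sigma)\to T_j\quad\text{with}\quad u(v)|_W=\pi_W^*v.
\]
The subspace $H^1_-(Z_W^\emptyset,\Sigma)\subseteq H^1_-(Z_W,\Sigma)$ consists of the classes vanishing on all collapsed saddle connections. For $v$ in this subspace, $\tau_i(u(v))=0$ whenever $W$ contains an edge of $\Gamma_i$.

Let $k\leq3$ be the number of $i\in J\setminus\{j\}$ for which $W$ contains no edge of $\Gamma_i$. Then $u(v)\in T_J$ for all $v$ in a subspace of $H^1_-(Z_W^\emptyset,\Sigma)$ of codimension at most $k$. Pullback is injective on absolute cohomology, and $\dim p(T_J)=2r_0$ in $H^1_-(Y^\emptyset)$. Hence
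\[
h(Z_W^\emptyset)\leq 2r_0+k.
\]
If $k=0$, this proves \eqref{eq:h}.

If $k>0$, choose $i$ such that $W$ contains no edge of $\Gamma_i$. Then collapsing $R_i$ does not change the stratum of $W$. The images of $T_{\{i,j\}}\subseteq T_j$ in $H^1_-(W)$ have even dimensions which differ by at most one, so they coincide. Thus $r_{\{i,j\}}=r_j\geq r-1$, and $r_0\geq r-3\geq4$. Since $h$ is even, we get $h(Z_W^\emptyset)\leq2r_0+2<4r_0-4$.

Every quotient of a component of $Y^\emptyset$ has an orbit closure of rank $r_0$, and so satisfies $h\geq2r_0$. Therefore \eqref{eq:h} shows that $Z_W^\emptyset$ is connected. By Lemma~\ref{lem:rh}, its degree over its minimal quotient is at most two. In particular, all components of $Y^\emptyset$ which come from $W$ have the same minimal quotient. By ($*$), the same is true for all components of $Y^\emptyset$.
\end{proof}

Since $Z$ has no automorphisms, the map $Y^\emptyset\to Z$ is canonical.

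\begin{definition}
Let $V$ be a component of $Y^I$. A cover $V\to V'$ has {\em level $d$} if each $R_i\cap V$, $i\in I$, is the preimage of a region of $V'$, and collapsing these regions turns $V'$ into a connected surface of degree $d$ over $Z$.
\end{definition}

By Proposition~\ref{prop:level}, each $\pi_W$ has level one or two. The restriction of $\pi_W^I$ to any component of $W^I$ has the same level. If the level is two, we write $\iota_W$ for the involution of $Z_W^\emptyset$ over $Z$. We say that $\iota_W$ {\em extends over $R_i$} if some involution of $Z_W^i$ preserves the region and agrees with $\iota_W$ outside of it.

Two covers of $V$ are {\em equivalent} if they differ by an isomorphism of the targets. We will compare covers using the following consequence of analytic continuation. If $f_1,f_2$ are defined on a connected surface, and $f_2$ is constant on the fibers of $f_1$ over a nonempty open set, then $f_2$ factors through $f_1$.

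\begin{prop}\label{prop:sym}
There are $s\in J$ and $d\in\{1,2\}$ with the following properties.
\begin{enumerate}
\item For $j\neq s$ and every component $W$ of $Y_j$, the cover $\pi_W$ has level $d$. If $d=2$, then $\iota_W$ does not extend over $R_s$.
\item Every component of $Y^s$ has a unique cover of level $d$, up to equivalence.
\end{enumerate}
\end{prop}

\begin{proof}
Call a component $V$ of $Y^i$ {\em symmetric} if it has a cover of level one. Suppose $V$ comes from a component $W$ of $Y_j$, $j\neq i$. We claim that
\begin{equation}\label{eq:sym}
\begin{gathered}
\text{$V$ is symmetric if and only if}\\
\text{$\pi_W$ has level one or $\iota_W$ extends over $R_i$.}
\end{gathered}
\end{equation}
If $\pi_W$ has level one, there is nothing to prove, so assume that it has level two. If $\iota_W$ extends, we compose $\pi_W^i|_V$ with the quotient by the extension. Conversely, a cover $V\to V'$ of level one agrees outside $R_i$ with the canonical map to $Z$. It therefore factors through a double cover $Z_W^i\to V'$, whose involution extends $\iota_W$.

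The criterion \eqref{eq:sym} depends only on $W$ and $i$. By ($*$), either all components of $Y^i$ are symmetric or none is. In the first case we call $i$ symmetric.

Suppose all $i\in J$ are symmetric. If some $\pi_W$ had level two, then $\iota_W$ would extend over each of the three regions of $Z_W$. The regions meet in only finitely many points, so these extensions would combine to a nontrivial automorphism of the minimal surface $Z_W$. Hence all $\pi_W$ have level one, and we take $d=1$ and any $s$. Part (2) holds because a cover of level one agrees with the map to $Z$ outside $R_s$.

Otherwise, let $s$ be an index which is not symmetric and take $d=2$. Part (1) follows from \eqref{eq:sym}. For (2), suppose a component $V$ of $Y^s$ has inequivalent covers $V\to V_1$ and $V\to V_2$ of level two. Comparing areas shows that they have the same degree. The intersection of the two function fields contains that of $V_{\min}$, and so it defines a cover $V\to V'$ of larger degree. Its general fibers are the classes of the equivalence relation generated by the fibers of the two given covers. Hence $R_s\cap V$ is a full preimage. The collapse of $V'$ is a proper quotient of the collapse of $V_1$, so it is $Z$. Then $V$ is symmetric, a contradiction.
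\end{proof}

We can now glue.

\begin{prop}\label{prop:glue}
The surface $Y^s$ is connected, and $Y_j$ is connected and minimal for each of the three indices $j\in J\setminus\{s\}$.
\end{prop}

\begin{proof}
Consider the surfaces $Z_W^s$, where $W$ runs over the components of the $Y_j$ with $j\neq s$. An isomorphism between two of them is {\em over $Z$} if it respects the regions and commutes with the maps from their complements to $Z$. By Proposition~\ref{prop:sym}(1), there is at most one such isomorphism. By Proposition~\ref{prop:sym}(2), one exists if $W^s$ and $W'^s$ share a component, and it identifies $\pi_W^s$ with $\pi_{W'}^s$ on every shared component. By ($*$), all $Z_W^s$ are thus canonically identified with a single surface $Z^s$, and the $\pi_W^s$ combine to a cover
\[
\rho^s:Y^s\to Z^s.
\]

Next fix $i\neq s$, and consider the surfaces $Z_W^{si}$, where $W$ runs over the components of the $Y_j$ with $j\neq s,i$. If $W^{si}$ and $W'^{si}$ share a component, then $\pi_W^{si}$ and $\pi_{W'}^{si}$ are equivalent on it, since both agree with $\rho^s$ outside $R_i$. The resulting isomorphism $Z_W^{si}\cong Z_{W'}^{si}$ induces the identity of $Z^s$, and is determined by this property. Because $J$ has four elements, every surface $Y^{\{s,i,l\}}$ occurring in ($*$) is one of these $Y_j$. So we again obtain a cover
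\[
\rho^{si}:Y^{si}\to Z^{si}.
\]
The region $R_i$ is a full preimage under $\rho^{si}$, and collapsing it gives back $\rho^s$. In particular, the $i$-th seam of $Y^s$ is a full preimage under $\rho^s$. All these covers have the same degree $n$.

In the rest of the proof we ignore finite sets of points. The three open sets
\[
U_i=Y\setminus\bigcup_{l\in J\setminus\{s,i\}}R_l,\qquad i\in J\setminus\{s\},
\]
cover $Y$. The set $U_i$ is also the complement of the two seams in $Y^{si}$, so it is a union of fibers of $\rho^{si}$. On the intersection of two of the $U_i$, the fibers of both maps are those of $\rho^s$. The three maps therefore define one equivalence relation $E\subseteq Y\times Y$. Near each point of the first factor, $E$ consists of the graphs of $n$ maps of the form $z\mapsto\pm z+c$.

Completing $E$, we get a closed flat surface with two covers $E\to Y$ of degree $n$. As $Y$ is minimal, (A) shows that they agree on each component of $E$. Thus $E$ is the diagonal and $n=1$. It follows that $Y^s=Z^s$ is connected, that each $Y_j$ with $j\neq s$ is connected, and that its minimal quotient has degree one.
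\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition~\ref{prop:generic}, the orbit closure of a component of $Y_j$ has rank $r$ or $r-1$ and dimension less than $\dim N$. Its genus is at most that of $Y$. It therefore suffices to show that \eqref{eq:hyp} implies $T=H^1_-(Y,\Sigma)$.

Label $J\setminus\{s\}=\{1,2,3\}$. For these three indices, Proposition~\ref{prop:glue}, together with \eqref{eq:hyp} and (B), gives
\[
T_j=H^1_-(Y_j,\Sigma)=\Ann(\Gamma_j)\subseteq H^1_-(Y,\Sigma).
\]
Suppose $\xi\neq0$ is an anti-invariant class in $H_1(\widehat Y,\widehat\Sigma;\CC)$ which vanishes on $T$. Then for $j=1,2,3$ it is represented by a nonzero anti-invariant chain $\xi_j$ on the preimage $\widehat\Gamma_j$ of $\Gamma_j$. Hence
\[
\xi_1-\xi_2=\partial f,\qquad \xi_1-\xi_3=\partial f',
\]
where $f$ and $f'$ are anti-invariant locally constant functions on the complement of $\widehat\Gamma_1\cup\widehat\Gamma_2\cup\widehat\Gamma_3$, viewed as $2$-chains. Both are nonzero, because the $\Gamma_j$ have no edge in common.

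Since $Y^s$ is connected, so is $Y\setminus(\Gamma_1\cup\Gamma_2\cup\Gamma_3)$. The space of such functions thus has dimension at most one, and $f$ is a multiple of $f'$. But $\partial f$ involves an edge of $\widehat\Gamma_2$, while $\partial f'$ does not. This contradiction shows that $N$ is a component of a stratum.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Suppose there is a nontrivial orbit closure of rank at least $R$ in genus at most $g$, and choose one of smallest dimension. By Theorem~\ref{thm:main} its rank is exactly $R$. The last statement is the case $R=6$.
\end{proof}

\begin{remark}
The hypothesis $r\geq7$ is used twice. It provides four indices in one part of the bipartite graph of Proposition~\ref{prop:four}. It also guarantees that the fourfold degeneration has rank at least three, which is needed for Proposition~\ref{prop:level}. We do not know whether Theorem~\ref{thm:main} holds for $r=4,5,6$. If it does, Mirzakhani's conjecture is equivalent to its rank three case.
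\end{remark}

\end{document}
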